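\documentclass[10pt]{amsart}
\usepackage[a4paper,text={145mm,225mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\g{\mathfrak g}\def\m{\mathfrak m}\def\r{\mathfrak r}\def\p{\mathfrak p}
\def\cB{\mathcal B}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\cT{\mathcal T}\def\cV{\mathcal V}\def\cW{\mathcal W}
\def\sm{\smallsetminus}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
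\DeclareMathOperator{\CS}{CS}\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{A ribbon good boundary link that is not freely slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a two-component good boundary link that is ribbon but is not freely slice, even topologically. It follows that the $4$-dimensional plus construction fails for the free group of rank two, already for the product of a $3$-manifold with an interval. The reason is that, for a certain Whitehead double, the perfect kernel survives in every homology cobordism over the free group.
\end{abstract}

\maketitle

\section{Introduction}

Topological surgery works in dimension four for all groups if and only if every good boundary link is freely slice \cite[Section~12.3]{FQ}. Here an $m$-component link $L$ is a \emph{good boundary link} if its group has a homomorphism $\phi$ to the free group $F_m$ that takes a set of meridians to a basis and has perfect kernel. It is \emph{freely slice} if it bounds disjoint locally flat discs in $D^4$ whose exterior has fundamental group freely generated by meridians. Cha, Kim and Powell \cite{CKP} gave a general sufficient condition for a good boundary link to be freely slice. Counterexamples to disc embedding and to surgery have recently been announced by OpenAI \cite{O1,O2,O3}.

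To slice a link freely one must find discs, and one must also control the fundamental group of their exterior. We show that the second task can be impossible even when the first has a smooth solution.

\begin{theoremalpha}\label{thm:A}
There is a two-component good boundary link $L$ that is ribbon but not freely slice.
\end{theoremalpha}

Two components is the minimum, since every one-component good boundary link is freely slice \cite[Theorem~11.7B]{FQ}. The link $L$ is smoothly concordant to the unlink, so no concordance invariant can decide whether a good boundary link is freely slice.

The tool normally used to correct a fundamental group is the plus construction. Let $X$ be a compact $4$-manifold and let $\pi_1(X)\to\pi$ be an epimorphism with perfect kernel. A \emph{manifold plus construction} is a map $X\to X^+$ to a compact topological $4$-manifold with $\pi_1(X^+)=\pi$, which is a homeomorphism between the boundaries, induces the given epimorphism, and is a $\Z\pi$-homology equivalence. Freedman and Quinn proved that it exists when $\pi$ is a good group \cite[Section~11.1]{FQ}. Write $M_L$ for the zero surgery on $L$, and $X_L$ for the exterior of the ribbon discs in Theorem~\ref{thm:A}. The fundamental group of each maps onto $F_2$ with perfect kernel.

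\begin{theoremalpha}\label{thm:B}
Neither $X_L$ nor $M_L\times[0,1]$ admits a manifold plus construction with fundamental group $F_2$.
\end{theoremalpha}

Both results come from a statement about one Whitehead double. Take two untwisted parallel copies of each component of the Borromean rings $B_1\cup B_2\cup B_3$. Whitehead double all six curves, using one positive and one negative clasp in each parallel pair. Call the resulting good boundary link $L_0$, and let $M_0$ be its zero surgery, with $\phi\colon\pi_1(M_0)\to F_6$.

\begin{theoremalpha}\label{thm:C}
Let $C$ be a compact connected oriented topological $4$-manifold that has $M_0$ as a boundary component. Suppose that $\phi$ extends over $\pi_1(C)$ and that $H_*(C,M_0;\Q F_6)=0$. Then the longitudes of the $B_i$, which lie in $\ker\phi$, have infinite order in $\pi_1(C)$.
\end{theoremalpha}

No condition is placed on the rest of $\partial C$. In particular, $M_0$ is not homology cobordant to itself, over $F_6$, by a cobordism with fundamental group $F_6$.

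Combining Theorem~\ref{thm:A} with a reflection theorem from \cite{O3} gives a statement about closed manifolds. This is the only result of ours that depends on a theorem from \cite{O1,O2,O3}.

\begin{corollaryalpha}\label{cor:D}
There is a group with a finite classifying space that acts freely, properly and cocompactly on an acyclic smooth $4$-manifold, but has no such action on a contractible topological $4$-manifold.
\end{corollaryalpha}

Here is the idea behind Theorem~\ref{thm:C}. A null-homotopy of a longitude would have bounded size, as measured in $F_6$. We pass to a finite cover of $C$ that looks like a deep binary tree with loops at its leaves, and we fill in the cover of $M_0$ by an explicit $4$-manifold. The longitude at the root becomes an iterated commutator of curves at the leaves, and the null-homotopy stays away from the walls dual to the loops. We then prove that no such commutator can die in the complement of these walls (Proposition~\ref{prop:key}).

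This last step uses the method introduced in \cite{O1,O2}, namely Chern--Simons potentials of walls reduced to positive characteristic. Our hypotheses are different, so we give complete proofs. Section~\ref{sec:comparison} says which ideas are taken from those papers and which are new.

\section{From homology cobordisms to ribbon links}\label{sec:ribbon}

In this section we assume Theorem~\ref{thm:C} and deduce the other results. A perfect subgroup dies in every free group, and $F_m$ is Hopfian. So for a good boundary link, every epimorphism from the link group to $F_m$ agrees with $\phi$ up to an automorphism of $F_m$. We use the following criterion.

\begin{proposition}[{\cite[Proposition~4.1]{CKP}}]\label{prop:criterion}
A boundary link $L$ is freely slice if and only if $M_L$ bounds a compact topological $4$-manifold $X$ with $\pi_1(X)$ free on the meridians and $H_2(X;\Z)=0$.
\end{proposition}

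Such an $X$ is homotopy equivalent to a wedge of circles \cite[Proposition~11.6C]{FQ}.

\subsection{The link $L$}
Cut $L_0$ open to get a string link $\sigma$ that bounds disjoint genus one Seifert surfaces with the standard Seifert matrix. Let $Q$ be its exterior, and let $H$ be the exterior of the trivial string link, a handlebody with $\pi_1(H)=F_6$. The zero framings identify $\partial Q$ with $\partial H$. Then $M_0=Q\cup-H$, and $\pi_1(Q)\to\pi_1(M_0)$ is onto.

The Seifert surfaces determine a map $Q\to H$ that is the identity on the boundary. The Seifert matrix is a diagonal sum of blocks $\big[\begin{smallmatrix}0&\varepsilon\\1-\varepsilon&0\end{smallmatrix}\big]$ with $\varepsilon\in\{0,1\}$. So the usual Mayer--Vietoris sequence shows that $Q\to H$ is a $\Z F_6$-homology equivalence.

Let $O$ be the two-component unlink. Choose a basis $\eta_1,\dots,\eta_6$ for a subgroup of index five in $\pi_1(S^3\sm O)=F_2$, and identify this subgroup with $F_6$. Represent the $\eta_j$ by a wedge of circles in $S^3\sm O$. After crossing changes the wedge is unknotted in $S^3$. We may therefore identify a neighbourhood of it with $H$, so that the missing strands are cylinders through which parallel strands of $O$ pass.

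Tie these cylinders into the string link $\sigma\sigma^{-1}$, and let $L$ be the resulting link. This is an infection by a string link, as in \cite{CFT}. Its effect on the exterior of $O$ is to replace $H$ by $Q\cup-Q$. Hence the exterior of $L$ maps to that of $O$ by a $\Z F_2$-homology equivalence, and $L$ is a good boundary link.

Spinning $\sigma$ through half a turn gives the standard ribbon concordance from the trivial string link to $\sigma\sigma^{-1}$, whose exterior is $Q\times[0,1]$. Parallel copies of it give a ribbon concordance from $O$ to $L$. Thus $L$ is ribbon. The exterior $X_L$ of the ribbon discs is obtained from $\natural^2\,S^1\times D^3$ by replacing $H\times[0,1]$ with $Q\times[0,1]$. So $X_L$ is $\Z F_2$-homology equivalent to a wedge of two circles, and in particular $\pi_1(X_L)\to F_2$ has perfect kernel.

\begin{proof}[Proof of Theorem~\ref{thm:A} assuming Theorem~\ref{thm:C}]
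Suppose that $X$ is the exterior of free slice discs for $L$, and identify $\pi_1(X)$ with $F_2$ using $\phi$. Let $X'$ be the five-fold cover with fundamental group $F_6$. The first copy of $Q$ in $M_L$ lifts to $\partial X'$. As $X'$ is aspherical, the inclusion $Q\to X'$ is a $\Z F_6$-homology equivalence. Orient $X'$ suitably and put
\[
C=(M_0\times[0,1])\cup_{Q\times\{1\}}X'.
\]
By excision $H_*(C,M_0\times\{0\};\Z F_6)=0$. Since $\pi_1(Q)\to\pi_1(M_0)$ is onto, $\pi_1(C)=F_6$ and $\ker\phi$ dies in $C$. This contradicts Theorem~\ref{thm:C}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
A manifold plus construction of $X_L$ would satisfy the conditions of Proposition~\ref{prop:criterion}.

Suppose that $C$ is a manifold plus construction of $M_L\times[0,1]$, and let $X=C\cup_{M_L}X_L$. Then $H_2(X;\Z)=H_2(X_L;\Z)=0$. The discs are ribbon, so $\pi_1(M_L)\to\pi_1(X_L)$ is onto, and therefore so is $F_2=\pi_1(C)\to\pi_1(X)$. This map is also injective, because $\phi$ extends over $X$. Again $L$ would be freely slice.
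\end{proof}

\subsection{Closed manifolds}
For a space $Y$ with collared boundary a $3$-manifold, fix a flag triangulation of the boundary with vertex set $\mathsf V$. Let $\mathcal R(Y)$ be the union of copies of $Y$ indexed by $(\Z/2)^{\mathsf V}$, glued along the dual cells of the vertices, as in the reflection construction of Davis.

\begin{theorem}[{\cite[Section~3.1]{O3}}]\label{thm:reflection}
Let $D$ be a compact connected oriented smooth $4$-manifold with connected boundary $M$ and free fundamental group $F$, with $\pi_1(M)\to F$ onto. Suppose that $D$ is homotopy equivalent to a wedge of circles and $2$-spheres, and that $\pi_2(D)$ has a hyperbolic $\Z F$-basis of framed immersed spheres with vanishing self-intersection invariants. Attach $3$-cells along this basis to get $D'$, and suppose that $(D',M)$ is an oriented $4$-dimensional Poincar\'e pair with $D'\simeq BF$.

Then $\mathcal R(D')$ is a finite aspherical complex. If it is homotopy equivalent to a closed topological $4$-manifold, then $M$ bounds a compact topological $4$-manifold with a homotopy equivalence to $D'$ that extends the inclusion of $M$ up to homotopy.
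\end{theorem}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Apply Quillen's plus construction to $X_L$. This gives a Poincar\'e pair with boundary $M_L$ whose total space is a $BF_2$. Since $X_L$ is parallelisable, the map from $X_L$ to this pair is a degree one normal map. It is a $\Z F_2$-homology equivalence, so its surgery obstruction vanishes. Surgeries on circles, including trivial ones, therefore turn $X_L$ into a manifold $D$ as in Theorem~\ref{thm:reflection} \cite[Chapter~5]{Wall}, and $D'$ is equivalent rel boundary to the plus construction.

Let $G=\pi_1(\mathcal R(D'))$. By Mayer--Vietoris, $\mathcal R(X_L)\to\mathcal R(D')$ is a $\Z G$-homology equivalence. The source is a closed PL $4$-manifold, hence is smoothable, and its $G$-cover is acyclic. If $G$ acted freely, properly and cocompactly on a contractible $4$-manifold, the quotient would be homotopy equivalent to $\mathcal R(D')$. Theorem~\ref{thm:reflection} and Proposition~\ref{prop:criterion} would then show that $L$ is freely slice.
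\end{proof}

\section{Construction of the $4$-manifold $Z$}\label{sec:construction}

We now state the obstruction on which Theorem~\ref{thm:C} rests.

\begin{definition}\label{def:walls}
A \emph{wall system} consists of the following.
\begin{enumerate}[label=(\roman*)]
\item A closed connected oriented topological $4$-manifold $Z$ with $b_1(Z)=n$ and $b_2(Z)=0$.
\item Disjoint bicollared closed connected $3$-manifolds $Y_1,\dots,Y_n\subset Z$, such that the manifold $W$ obtained by cutting along them is connected. We orient them so that $\partial W=\bigsqcup\,(Y_i^+\sqcup-Y_i^-)$.
\item A knot in each $Y_i$, whose copy in $Y_i^+$ bounds a locally flat disc $\Delta_i\subset W$. The discs $\Delta_i$ are disjoint.
\end{enumerate}
Let $E$ be the exterior of the discs in $W$. Choose a point on the peripheral torus of each knot, and join its two copies to a basepoint of $E$ by any paths. Using these paths, let $\alpha_i\in\pi_1(E)$ be the meridian of the knot in $Y_i^+$, and let $\beta_i\in\pi_1(E)$ be the class of the knot in $Y_i^-$. Both may be given either orientation.
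\end{definition}

Define \emph{iterated commutators} recursively. A nonzero power of a letter is one. So is a nonzero power of $[u,v]$, if $u$ and $v$ are iterated commutators in disjoint sets of letters.

\begin{proposition}\label{prop:key}
For every wall system, and every iterated commutator $\omega$ that uses all of $n$ letters, we have $\omega(\alpha_1\beta_1,\dots,\alpha_n\beta_n)\ne1$ in $\pi_1(E)$.
\end{proposition}

The proof occupies Sections~\ref{sec:algebra}--\ref{sec:key}. In this section we build a wall system from a counterexample to Theorem~\ref{thm:C}. Colours $i$ are taken in $\Z/3$.

\subsection{The manifold $M_0$}
Let $K$ be the exterior of the twelve-component link made of four untwisted parallel copies of each $B_i$. The copies of $B_i$ have \emph{colour} $i$.

\begin{lemma}\label{lem:M0}
The manifold $M_0$ is obtained from $K$ by identifying its boundary tori in pairs, with two pairs $t_i$, $s_i$ of each colour $i$. In each pair, the meridian of either torus is identified with the $\varepsilon$th power of the longitude of the other, where $\varepsilon=\pm1$ depends only on the pair.
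\end{lemma}

\begin{proof}
Take a $2$-handle with one positive and one negative self-plumbing, and consider the complement of the attaching region in its boundary. It is the product of a four-holed disc with $S^1$, with the four holes identified in pairs by maps that exchange base and fibre.

The standard diagram for a kinky handle \cite[Section~2]{F82}, \cite[Section~12.2]{FQ} describes the same manifold differently. It is obtained from a solid torus by zero surgery on Whitehead doubles, one of each sign, of two parallel copies of the core. The longitude of this solid torus is the fibre. Because the two signs cancel, its meridian is the boundary of the base disc. Now substitute this manifold for a neighbourhood of each $B_i$.
\end{proof}

The six tori define a map from $M_0$ to the wedge $\Gamma$ of six circles $t_i$, $s_i$. It is onto on fundamental groups, so we may take it to induce $\phi$. Choose paths from a basepoint of $K$ to the twelve boundary tori, with endpoints matching under the identifications. We can do this so that the four tori of colour $i$ have the same longitude $\lambda_i$, their meridians multiply to a meridian $m_i$ of $B_i$, and
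\begin{equation}\label{eq:bor}
\lambda_i=[m_{i+1},m_{i+2}^{-1}].
\end{equation}

Let $C$ be as in Theorem~\ref{thm:C}, and extend the map to $C\to\Gamma$. Suppose for a contradiction that $\lambda_{i_0}^r$ is null-homotopic in $C$ for some $i_0$ and some $r\ne0$. Lift a null-homotopy to the $F_6$-cover. Its image in the universal cover of $\Gamma$ lies at distance less than $d$ from the base vertex, for some integer $d\geq1$.

\subsection{A finite cover}
Take a rooted full binary tree of depth $d$. Give the root the colour $i_0$, and give the two children of a vertex $v$ of colour $c(v)$ the other two colours. For each vertex $v$ of the tree add three auxiliary vertices $v_0,v_1,v_2$, with $c(v_j)=j$. Define two self-maps $T$ and $S$ of the set of all vertices by
\[
T(v_j)=S(v_j)=v_{j+1},\qquad S(v)=v_{c(v)+2},\qquad
T(v)=\begin{cases}S(v)&\text{if $v$ is the root,}\\ \text{the parent of $v$}&\text{otherwise.}\end{cases}
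\]
Both maps change the colour of every vertex, and both are injective on each colour class. Let $t_i$ act as the product of the disjoint transpositions $(x,T(x))$ with $c(x)=i$. Let $s_i$ act in the same way, using $S$. This action defines a finite connected cover $\Gamma'\to\Gamma$, in which each transposition contributes two edges and each fixed point contributes a loop.

Direct the two edges of a transposition from $x$ to $T(x)$, respectively to $S(x)$. Direct the loops arbitrarily. Thus every edge has a \emph{tail} and a \emph{head}. We record two properties.
\begin{enumerate}[label=(\alph*)]
\item At every vertex $x$, all four edge ends of colour $c(x)$ are tails.
\item Let $v$ be a vertex of the tree and let $j\neq c(v)$. There is an $s_j$-loop at $v$. If $v$ is a leaf there is also a $t_j$-loop at $v$. Otherwise two $t_j$-edges join $v$ to its child of colour $j$.
\end{enumerate}
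Call the $t_j$-loops at the leaves \emph{marked}. There are $n=2^{d+1}$ of them, and they are at distance $d$ from the root in $\Gamma'$.

Let $M'\subset C'$ be the corresponding covers of $M_0\subset C$. Then $M'$ is a union of copies $K_x$ of $K$, one for each vertex, and $H_*(C',M';\Q)=0$.

\subsection{Filling in the cover}
The edge ends at $x$ label the components of the link defining $K_x$. By (a), the components labelled by heads are among those of colour different from $c(x)$. The latter form an unlink, since they are parallel copies of two Borromean components. Take standard discs in $D^4$ for this unlink, and let $D_x$ be the exterior of the discs bounded by the head components.

The boundary of $D_x$ is the union of $K_x$ and twelve solid tori. At a head the longitude bounds a disc, and at a tail the meridian does. By Lemma~\ref{lem:M0}, the identification of tori along an edge $e$ extends to an identification of the two solid tori. Call the resulting solid torus $U_e$. Gluing the $D_x$ along the $U_e$ gives a $4$-manifold $V$ with $\partial V=M'$. The map $M'\to\Gamma'$ extends over $V$, with $U_e$ the preimage of the midpoint of $e$.

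\begin{claim}
The map $V\to\Gamma'$ is an isomorphism on integral homology.
\end{claim}

\begin{proof}
Each $D_x$ is homotopy equivalent to a wedge of circles, and $H_1(D_x)$ has the head meridians as a basis. The core of $U_e$ is a meridian at the head of $e$. At the tail it is a longitude, which is null-homologous since all linking numbers vanish. So $\bigoplus_eH_1(U_e)\to\bigoplus_xH_1(D_x)$ is an isomorphism. Apply the Mayer--Vietoris sequence.
\end{proof}

It follows that $V\cup_{M'}C'$ has the rational homology of $\Gamma'$. Let $Z_0$ be its double. By duality $b_1(Z_0)=b_1(\Gamma')$ and $b_2(Z_0)=0$. Folding gives a map $Z_0\to\Gamma'$.

Make this map transverse to the midpoints of the marked edges \cite[Section~9.5]{FQ}, without changing it on $V$ or outside the preimages of these edges. For a marked edge $e$, let $Y_e$ be the component of the preimage of its midpoint that contains $U_e$. Take the core of $U_e$ as the knot in $Y_e$. On the tail side this knot is a component of the unlink above, so it bounds a standard disc $\Delta_e\subset D_x$. These discs are disjoint.

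The lifts of the chosen paths in $K$ form a copy of $\Gamma'$ in $M'$. Delete its marked edges to get a connected graph $\Gamma''$. Represent a basis of $\pi_1(\Gamma'')$ by disjoint circles in the interior of $V$ that miss the $Y_e$ and the $\Delta_e$, and perform surgery on them. The circles are independent in $H_1(Z_0;\Q)$. So the resulting manifold $Z$ has $b_1(Z)=n$ and, by Euler characteristic, $b_2(Z)=0$. Cutting $Z$ along the $Y_e$ gives a connected manifold, since both sides of every $Y_e$ are joined to $\Gamma''$. We have constructed a wall system.

\begin{proof}[Proof of Theorem~\ref{thm:C} assuming Proposition~\ref{prop:key}]
All loops in $\Gamma''$ are trivial in $\pi_1(E)$. Hence the based meridians and longitudes of all the $K_x$ are well defined elements of $\pi_1(E)$, and the identifications of Lemma~\ref{lem:M0} hold in $\pi_1(E)$ along every unmarked edge. For a vertex $v$ of the tree, write $m_j(v)$ and $\lambda_j(v)$ for the elements coming from $K_v$, and put $\lambda(v)=\lambda_{c(v)}(v)$.

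Let $j\ne c(v)$. Then $\lambda_j(v)$ is a longitude of an unlink whose exterior lies in $E$, so $\lambda_j(v)=1$. The two meridians at the ends of the $s_j$-loop at $v$ are powers of $\lambda_j(v)$, so they are trivial too. Now use (b).
\begin{itemize}
\item If $v$ has a child $v'$ of colour $j$, then the other two meridians of colour $j$ both equal $\lambda(v')^{\varepsilon}$. So $m_j(v)=\lambda(v')^{\pm2}$.
\item If $v$ is a leaf, with marked $t_j$-loop $e$, then the other two meridians are $\alpha_e$ and $\beta_e$. So $m_j(v)=(\alpha_e\beta_e)^{\pm1}$ for suitable orientations.
\end{itemize}
By \eqref{eq:bor} and induction, $\lambda(\mathrm{root})^r$ is an iterated commutator in the $n$ elements $\alpha_e\beta_e$.

On the other hand, the null-homotopy of $\lambda_{i_0}^r$ lifts to a null-homotopy of $\lambda(\mathrm{root})^r$ in $C'$. By the choice of $d$, its image in $\Gamma'$ misses the marked edges, so it misses the walls. It also misses the discs and the surgery circles, which lie in $V\sm M'$. Thus $\lambda(\mathrm{root})^r=1$ in $\pi_1(E)$, contradicting Proposition~\ref{prop:key}.
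\end{proof}

\section{Marked potentials in positive characteristic}\label{sec:algebra}

This section is purely algebraic. Let $k$ be a field of characteristic other than two, and let $\g=\mathfrak{sl}_2(k)$, with the form $\langle x,y\rangle=\tr(xy)$. Congruences between $\g$-valued power series are read coordinatewise. Let $a_i$ be a $\g$-valued variable, and let $(a_i)$ be the ideal generated by its three coordinates. Put
\[
\cB_i=k[a_i]/(a_i)^2,\qquad \cB=\cB_1\otimes\dots\otimes\cB_n.
\]

\begin{definition}\label{def:potential}
A \emph{marked potential} is a pair $P\in k[[z]]$, $q\in\g\otimes k[[z]]$, in finitely many variables $z$, with $q(0)=0$ and with the following symmetry. For every $x\in\g$ there is a derivation $u$ of $k[[z]]$ such that $u(P)=0$ and $u(q)\equiv[q,x]$ modulo the Jacobian ideal $(\partial P)$.
\end{definition}

Given marked potentials $(P_i,q_i)$ in variables $z_i$, for $i=1,\dots,n$, take two copies $z^\pm$ of all the variables and put
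\begin{equation}\label{eq:Psi}
\Psi=\sum_i\Big(P_i(z_i^+)+\langle a_i,q_i(z_i^+)\rangle-P_i(z_i^-)\Big)\in\cB[[z^+,z^-]].
\end{equation}
A \emph{graph} is a substitution $z^-=\psi(w)$, $z^+=w+\psi(w)$, where $\psi$ has entries in the maximal ideal of $\cB[[w]]$. We write $h|$ for the result of making this substitution in $h$. Let $\r\subset\cB[[w]]$ be the ideal generated by the entries of $(\partial\Psi/\partial z^\pm)|$.

Finally, let $f$ be a power series in $\g$-valued variables $a_1,y_1,\dots,a_n,y_n$. We assume that each monomial of $f$ involves $a_i$ or $y_i$ for every $i$. We also assume that its degree $n$ part is $\Lambda(a_1+\varepsilon_1y_1,\dots,a_n+\varepsilon_ny_n)$, for a multilinear form $\Lambda$ on $\g$ and signs $\varepsilon_i$.

\begin{proposition}\label{prop:algebra}
Suppose that $k$ has characteristic $\ell>3$, and that some graph satisfies
\begin{enumerate}[label=\textup{(G\arabic*)}]
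\item $\Psi|=0$;
\item $q_i(z_i^+)|\equiv0$ modulo $\r+(a_i)$, for every $i$;
\item $f\big(a_1,q_1(z_1^-),\dots,a_n,q_n(z_n^-)\big)\big|\in\r$.
\end{enumerate}
Then $\Lambda=0$.
\end{proposition}

\subsection{One potential}
Fix a marked potential and drop the index. Let $\Omega$ be the algebra of differential forms over $k[z]/(z_1^\ell,z_2^\ell,\dots)$. It is finite dimensional, and the exterior derivative $d$ is defined on it. We extend $d$ linearly over $\cB_i$. Let $\cH$, $\cH^+$ and $\cH^-$ be the homology groups of
\[
(\Omega,\ dP\wedge{}),\qquad\big(\cB_i\otimes\Omega,\ d(P+\langle a,q\rangle)\wedge{}\big),\qquad(\Omega,\ -dP\wedge{}).
\]
On each of them $d$ induces a differential $\delta$, which satisfies $\delta(gh)=dg\wedge h+g\,\delta h$ for functions $g$. The ideal $(\partial P)$ acts trivially on $\cH$, since contraction with $\partial/\partial z_j$ is a null-homotopy for $\partial P/\partial z_j$.

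The coefficient of $\prod z_j^{\ell-1}dz_j$ in a wedge product gives a pairing $(\,\cdot\,,\,\cdot\,)\colon\cH\times\cH^-\to k$. Functions are self-adjoint for it. So is $\delta$, up to sign, because this coefficient vanishes on $d\Omega$.

Setting $a=0$ gives a map $\pi\colon\cH^+\to\cH$, which is part of an exact sequence
\begin{equation}\label{eq:exact}
\cH^+\xrightarrow{\ \pi\ }\cH\xrightarrow{\ dq\wedge\ }\g\otimes\cH\xrightarrow{\ j\ }\cH^+,\qquad j(h)=\langle a,h\rangle.
\end{equation}
For $x\in\g$, multiplication by $\langle a,x\rangle$ on $\cH^+$ is the map $h\mapsto j(x\otimes\pi h)$. Define
\[
\cK=\{h\in\cH: qh=0,\ dq\wedge h=0\},\qquad\cM=\pi^{-1}(\cK)\otimes\cH^-.
\]
These are complexes under $\delta$. We let $a$ act on the first factor of $\cM$, and we let $q$ act on the second. Put $\Tr(h\otimes h')=(\pi h,h')$.

From now on, cycles and boundaries refer to $\delta$. A linear functional is \emph{closed} if it vanishes on boundaries. Two closed functionals are \emph{equivalent}, written $\simeq$, if they agree on cycles. By the K\"unneth theorem, products of functionals on a tensor product respect both notions.

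\begin{lemma}\label{lem:functional}
For every $\tau\in\g$ and every sign $\varepsilon$ there is a functional $\eta$ on $\cM$ with the following properties. For each nonconstant monomial $g$ in the coordinates of $a$ and $q$, the functional $\eta\circ g$ is closed, and $\eta\circ g\simeq0$ if $\deg g\geq2$. Moreover
\[
\eta\circ\langle x,a+\varepsilon q\rangle\simeq\langle x,\tau\rangle\Tr\qquad\text{for all }x\in\g.
\]
\end{lemma}

\begin{proof}
Let $\bar\cK$ be the $\delta$-homology of $\cK$. Let $\cT=(dq\wedge\cH)\cap(\g\otimes\cK)$, and let $\cW\subset\g\otimes\bar\cK$ consist of the classes of the cycles in $\cT$.

We first show that $\cW=\g\otimes\cV$ for some subspace $\cV\subset\bar\cK$. Fix $x\in\g$, take $u$ as in Definition~\ref{def:potential}, and let $\iota$ be contraction with $u$. Since $u(P)=0$, the operator $\iota$ acts on $\cH$. It commutes with $q$, and its anticommutator with $dq\wedge{}$ is $[q,x]$. So it preserves $\cK$. Therefore $\mathcal L=\delta\iota+\iota\delta$ preserves $\cK$ and acts as zero on $\bar\cK$. On $\cH$ we have
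\[
dq\wedge\mathcal Lh=\mathcal L(dq\wedge h)-[dq\wedge h,x].
\]
If $dq\wedge h$ is a cycle in $\cT$, then so is $dq\wedge\mathcal Lh$, and its class is $(\operatorname{ad}x\otimes1)$ applied to the class of $dq\wedge h$. Thus $\cW$ is invariant under every $\operatorname{ad}x\otimes1$. These operators generate $\operatorname{End}(\g)\otimes1$, so $\cW$ has the asserted form.

Choose cycles $h_\nu\in\cK$ whose classes form a basis of $\bar\cK$ containing a basis of $\cV$. Let $\kappa_\nu$ be closed functionals on $\cK$ dual to them. Then
\[
\Tr\simeq\sum_\nu\Tr_\nu,\qquad\text{where }\Tr_\nu=\kappa_\nu\pi\otimes(h_\nu,\cdot\,).
\]
It suffices to construct a functional $\eta_\nu$ for each $\Tr_\nu$, and then add.

\emph{Suppose that $[h_\nu]\notin\cV$.} Then $\kappa_\nu$ annihilates $\cV$. So the closed functional $x\otimes h\mapsto\langle x,\tau\rangle\kappa_\nu(h)$ on $\g\otimes\cK$ vanishes on the cycles in $\cT$. It is therefore equivalent to a closed functional that vanishes on all of $\cT$. By \eqref{eq:exact}, the latter has the form $\hat\kappa\circ j$ for some functional $\hat\kappa$ on $\pi^{-1}(\cK)$. Put $\eta_\nu=\hat\kappa\otimes(h_\nu,\cdot\,)$. Since $qh_\nu=0$ and $(a)^2=0$, we have $\eta_\nu\circ g=0$ unless $g$ is a coordinate of $a$. Finally $\eta_\nu\circ\langle x,a\rangle$ is closed and is equivalent to $\langle x,\tau\rangle\Tr_\nu$.

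\emph{Suppose that $[h_\nu]\in\cV$.} Choose $h\in\cH$ such that $dq\wedge h$ is a cycle in $\g\otimes\cK$ representing $\varepsilon\tau\otimes[h_\nu]$. Put $\eta_\nu=\kappa_\nu\pi\otimes(-\delta h,\cdot\,)$. Then $\eta_\nu\circ g=0$ if $g$ involves $a$. If $g$ is a monomial in $q$, then
\[
g\cdot(-\delta h)=dg\wedge h-\delta(gh).
\]
When $\deg g\geq2$ we have $dg\wedge h=0$, because the coordinates of $q$ annihilate those of $dq\wedge h$. So $g\cdot(-\delta h)$ is a boundary. When $g=\langle x,\varepsilon q\rangle$, it is a cycle homologous to $\langle x,\tau\rangle h_\nu$. Since $g$ is self-adjoint, $\eta_\nu$ has the required properties.
\end{proof}

\subsection{The class of a graph}

\begin{proof}[Proof of Proposition~\ref{prop:algebra}]
Consider the forms over $\cB[z^+,z^-]$ modulo the $\ell$th powers of the variables $z^\pm$, with differential $d\Psi\wedge{}$. The homology of this complex is $\bigotimes_i(\cH_i^+\otimes\cH_i^-)$.

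Let $v=z^--\psi(z^+-z^-)$. Its entries $v_j$ generate the kernel of $h\mapsto h|$. They lie in the maximal ideal, so $v_j^\ell=0$ in the truncated ring. Put
\[
\Theta=\prod_jv_j^{\ell-1}dv_j.
\]
Then $v_j\Theta=0$, $dv_j\wedge\Theta=0$ and $d\Theta=0$. By (G1) we have $\Psi\in(v)$, and so $d\Psi\wedge\Theta=0$. Thus $\Theta$ defines a class $[\Theta]$ with $\delta[\Theta]=0$. A function $h$ with $h|\in\r$ lies in $(v)+(\partial\Psi/\partial z^\pm)$, so it annihilates $[\Theta]$.

Apply this observation with $a_i$ set to zero. By (G2), the operator $q_i\circ\pi$ on the factor $\cH_i^+$ annihilates $[\Theta]$. So does $dq_i\wedge\pi$, by \eqref{eq:exact}. Hence $[\Theta]\in\bigotimes_i\cM_i$. By (G3) we have $f\cdot[\Theta]=0$.

The functional $\bigotimes_i\Tr_i$ is computed, up to sign, by setting $a=0$ and $z^+=z^-=z$ and taking the top coefficient. This substitution turns $v$ into $z$. Therefore $(\bigotimes_i\Tr_i)[\Theta]=\pm1$.

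Given $\tau_1,\dots,\tau_n\in\g$, let $\eta_i$ be supplied by Lemma~\ref{lem:functional} for $\tau_i$ and $\varepsilon_i$. Apply $\bigotimes_i\eta_i$ to $f\cdot[\Theta]$. Each monomial of $f$ is a product of nonconstant monomials $g_1,\dots,g_n$, one for each index. If its degree exceeds $n$, then some $g_i$ has degree at least two, and the monomial contributes zero. The degree $n$ part contributes $\pm\Lambda(\tau_1,\dots,\tau_n)$. So $\Lambda=0$.
\end{proof}

A complex power series is \emph{algebraic} if it is algebraic over the polynomial ring.

\begin{corollary}\label{cor:algebra}
Proposition~\ref{prop:algebra} also holds for $k=\C$, provided that the $P_i$, the $q_i$ and $f$ are algebraic.
\end{corollary}

\begin{proof}
Conditions (G1)--(G3) form a finite system of equations with algebraic coefficients. The unknowns are the components of $\psi$ and of the coefficients expressing the ideal memberships, and they are power series in $w$. By Artin approximation \cite[Theorem~1.10]{Artin} there is an algebraic solution with the same constant terms. In the same way, the derivations and ideal memberships in Definition~\ref{def:potential}, for $x$ in a basis of $\g$, can be taken to be algebraic.

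By Eisenstein's theorem, the coefficients of these finitely many algebraic series lie in a finitely generated subring of $\C$. If $\Lambda\ne0$, adjoin the inverses of $6$ and of a nonzero coefficient of $\Lambda$. Reduction modulo a maximal ideal then gives data over a finite field that contradict Proposition~\ref{prop:algebra}.
\end{proof}

\section{The potential of a knot}\label{sec:knot}

From now on $k=\C$. Coefficient rings $S$ are complete Noetherian local $\C$-algebras with residue field $\C$, and $\m$ is the maximal ideal of the ring in use. A \emph{representation} over $S$ is a homomorphism to $\SL_2(S)$ that is trivial modulo $\m$. We parametrise such matrices by the algebraic bijection
\[
\gamma(y)=y+\sqrt{1-\det y},\qquad y\in\g\otimes\m.
\]
Note that $\gamma(-y)=\gamma(y)^{-1}$, that $\log\gamma(y)=y+O(y^3)$, and that $\gamma(a_i)=\exp(a_i)$ over $\cB_i$.

\subsection{Charts}
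Let $X^\circ$ be a finite connected complex, and let $X$ be obtained from it by attaching $2$-cells along based loops $\alpha_1,\dots,\alpha_n$. A representation of $\pi_1(X^\circ)$ over a $\cB$-algebra is \emph{admissible} if it sends each $\alpha_i$ to $\gamma(a_i)$.

\begin{lemma}\label{lem:chart}
Let $x$ be linear coordinates on $H^1(X;\g)$ and let $R=\cB[[x]]$. There is an ideal $I\subset\m^2+(a_1,\dots,a_n)$ and a universal admissible representation over $R/I$. Both are given by algebraic power series.

Let $J\subset S$ be an ideal with $\m J=0$, and let $s\colon R\to S$ be a $\cB$-algebra map with $s(I)\subset J$. The resulting representation over $S/J$ has a natural obstruction class in $H^2(X;\g)\otimes J$. The following are equivalent: the class vanishes; the representation has an admissible lift to $S$; $s(I)=0$.
\end{lemma}

\begin{proof}
We may assume that $X^\circ$ has one vertex. Assign a matrix $\gamma(y)$ to each $1$-cell. Each $2$-cell of $X$ then gives one $\g$-valued algebraic equation. At $a=0$ the linear part of this system is the coboundary $C^1(X;\g)\to C^2(X;\g)$. Use the implicit function theorem to eliminate a complement of the cocycles. The remaining equations generate $I$.

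Now lift the matrices from $S/J$ to $S$. The errors in the equations form a cellular $2$-cochain with values in $\g\otimes J$. It is a cocycle, as usual, since all $3$-cells of $X$ lie in $X^\circ$. Changing the lifts changes it by an arbitrary coboundary. So its class vanishes exactly when an admissible lift exists.

Such a lift is classified by a map $s'\equiv s \pmod J$ with $s'(I)=0$. Since $I\subset\m^2+(a_1,\dots,a_n)$ and $\m J=0$, the maps $s$ and $s'$ agree on $I$. This proves the last equivalence.
\end{proof}

We will also use the following form of Tougeron's implicit function theorem.

\begin{lemma}\label{lem:tougeron}
Let $\Phi\in S[[z]]$ and let $s$ be a tuple in $\m$. Suppose that the first and second derivatives of $\Phi$ at $s$ lie in $\m$, and put $J=(\partial\Phi(s))$. For every $c\in J^2$ there is a tuple $s'\equiv s\pmod J$ such that $\Phi(s')=\Phi(s)+c$ and $(\partial\Phi(s'))=J$.
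\end{lemma}

\begin{proof}
Let $v=\partial\Phi(s)$, and write $c=v^TN_0v$ for a matrix $N_0$. By Taylor's formula, $\Phi(s+h)=\Phi(s)+v^Th+h^TG(h)h$, where $G(h)$ has entries in $\m$. Solve $N=N_0-N^TG(Nv)N$ by iteration and put $s'=s+Nv$. Then $\Phi(s')=\Phi(s)+c$, and $\partial\Phi(s')$ is obtained from $v$ by a matrix congruent to the identity modulo $\m$.
\end{proof}

\subsection{The Chern--Simons function}
A \emph{connection} over $S$ on a smooth manifold is a $\g$-valued $1$-form $A$ with coefficients in $\m$, the tensor product being completed. Its curvature is $F=dA+A\wedge A$. We use the following standard facts; see \cite{GM}. Every representation is the holonomy of a flat connection. Flat connections with the same holonomy are gauge equivalent. Gauge transformations are exponentials of $0$-forms, so they lift along surjections of rings and extend from closed submanifolds.

On a closed oriented $3$-manifold $Y$ put $\CS(A)=\frac12\int_Y\tr(A\wedge dA+\frac23A\wedge A\wedge A)$. If a dot denotes the derivative with respect to a parameter, then
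\begin{equation}\label{eq:variation}
\CS(A)^{\textstyle\cdot}=\int_Y\tr(\dot A\wedge F).
\end{equation}
It follows that $\CS$ is gauge invariant.

Suppose that two connections are flat modulo an ideal $I$, and have conjugate holonomy modulo $I$. After a gauge transformation they are congruent modulo $I$. Applying \eqref{eq:variation} along the segment joining them shows that their Chern--Simons values agree modulo $I^2$. All of this holds for $\mathfrak{gl}_2$-valued connections as well.

\begin{lemma}\label{lem:algebraic}
Let $R$ be the ring of algebraic power series in $z$, with completion $\hat R$, and let $I\subset\m$ be an ideal of $R$. Let $\rho\colon\pi_1(Y)\to\SL_2(R/I)$ be trivial modulo $\m$. If a connection $A$ over $\hat R$ is flat modulo $I$ with holonomy $\rho$, then $\CS(A)\in R+I^2\hat R$.
\end{lemma}

\begin{proof}
Take a primary decomposition of $I^2$. Choose $\nu$ so that each $\p$-primary component contains the symbolic power $\p^{(\nu)}$. By the preceding paragraph, we are free to choose $A$. We first choose it so that
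\begin{equation}\label{eq:jets}
\partial\CS(A)/\partial z_j\in R+I^\nu\hat R\qquad\text{for all }j.
\end{equation}

Let $g_{bc}\in\SL_2(R/I)$ be constant transition matrices for $\rho$ on a finite good cover of $Y$. Let $\chi_b$ be smooth functions subordinate to the cover, with $\sum\chi_b^2=1$. The block matrix $e=(\chi_b\chi_cg_{bc})$ is an idempotent over the algebraic tensor product $C^\infty(Y)\otimes R/I$. The connection $e\circ d$ on its image is the flat connection with holonomy $\rho$.

Lift $e$ to an idempotent over $C^\infty(Y)\otimes R/I^{\nu+1}$, and then to an idempotent $\tilde e$ over the completed tensor product of $C^\infty(Y)$ and $\hat R$. Modulo $\m$ the image of $\tilde e$ has a parallel frame, which we lift. Let $\mathbf d$ be the exterior derivative in both $Y$ and $z$. In the lifted frame, $\tilde e\circ\mathbf d$ has the form $\mathbf d+A+\sum A_jdz_j$. Here $A$ is a $\mathfrak{gl}_2$-valued connection, flat modulo $I$, with holonomy conjugate to $\rho$.

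The trace of the square of the total curvature is $\tr(\tilde e\,(\mathbf d\tilde e)^4)$. The integral over $Y$ of its $dz_j$-component is
\[
\pm2\int_Y\tr\big((\partial_jA-d_AA_j)\wedge F\big)=\pm2\,\partial_j\CS(A),
\]
by the Bianchi identity and \eqref{eq:variation}. Modulo $I^\nu$ the integrand has coefficients in $R/I^\nu$. This proves \eqref{eq:jets}.

Put $P=\CS(A)$, and let $\p$ be an associated prime of $I^2$. We have $P(0)=0$, so $P$ lies in the radical of its Jacobian ideal. That ideal is contained in $I\hat R$, by \eqref{eq:variation}. Since $R$ is excellent, $\p\hat R$ is radical, and so $P\in\p\hat R$. Together with \eqref{eq:jets}, this shows that all derivatives of $P$ of order less than $\nu$ lie in $R+\p\hat R$.

By Noether normalisation, choose linear coordinates $z=(z',z'')$ such that $R/\p$ is a finite extension of the ring $R'$ of algebraic series in $z'$. Consider the map of finite $R'$-modules
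\[
R/\p^{(\nu)}\longrightarrow\bigoplus_{|\kappa|<\nu}R/\p,\qquad h\longmapsto(\partial_{z''}^\kappa h)_\kappa.
\]
It is injective. Indeed, the extension of fraction fields is separable, so the Jacobian with respect to $z''$ of a regular system of parameters of $R_\p$ is invertible. The completion of this map sends $P$ into the uncompleted target. By faithful flatness, $P\in R+\p^{(\nu)}\hat R$.

Thus $P$ is algebraic modulo each primary component of $I^2$. Now apply faithful flatness to the inclusion of $R/I^2$ in the direct sum of its primary quotients. This gives $P\in R+I^2\hat R$.
\end{proof}

\subsection{The potential}
Let $Y$ be a closed connected oriented $3$-manifold containing a framed knot. Let $Y^\circ$ be the knot exterior, with meridian $\alpha$ and longitude $\beta$, and let $Y'$ be the result of surgery. Apply Lemma~\ref{lem:chart} with $n=1$ to $Y^\circ$ and $\alpha$. The complex $X$ is $Y$ minus a ball. We get a ring $R=\cB_1[[z]]$, an ideal $I$ and a universal representation $\rho$. Let $I_0\subset\C[[z]]$ be the image of $I$ at $a=0$.

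Choose $b\in\g\otimes\m$ with $\exp b\equiv\rho(\beta)$ modulo $I$. Since $\alpha$ and $\beta$ commute, $[a,b]\equiv0$ modulo $I$. Let $\theta_1,\theta_2\in\mathbb R/\Z$ be the coordinates along $\alpha$ and $\beta$. Choose a connection $A$ over $R$ on $Y^\circ$ that is flat modulo $I$ with holonomy $\rho$, and that equals $a\,d\theta_1+b\,d\theta_2$ near the boundary.

Extend $A$ over the surgery solid torus by $a\,d\theta_1+\chi\,b\,d\theta_2$, where $\chi$ is a radial function equal to $0$ near the core and to $1$ near the boundary. Define
\[
\Phi=\CS_{Y'}(A)=P(z)+\langle a,p(z)\rangle\in R.
\]
On the surgery solid torus, $\tr(\dot A\wedge F)=\langle\dot a,b\rangle\,d\theta_1\wedge d\chi\wedge d\theta_2$. So, for one of the two orientations of $\beta$, which we now fix, \eqref{eq:variation} becomes
\begin{equation}\label{eq:polarised}
\dot\Phi=\int_{Y^\circ}\tr(\dot A\wedge F)+\langle\dot a,b\rangle.
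\end{equation}

At $a=0$ we can instead extend $A$ over $Y$, by $b\,d\theta_2$. The Chern--Simons integrand then vanishes on both solid tori, so
\begin{equation}\label{eq:closed}
P=\CS_Y(A|_{a=0}).
\end{equation}

\begin{proposition}\label{prop:knot}
We have $I=(\partial\Phi/\partial z)$ and $P\in\m^3$. After a change of the coordinates $z$ over $\cB_1$, there is an algebraic marked potential $(P,q)$ such that
\[
\Phi=P+\langle a,\log\gamma(q)\rangle\qquad\text{and}\qquad\rho(\beta)\equiv\gamma(q)\ \text{ modulo }I+(a).
\]
\end{proposition}

\begin{proof}
By \eqref{eq:polarised}, $(\partial\Phi/\partial z)\subset I$. Modulo $\m I$, the curvature $F$ is a closed $2$-form on $Y^\circ$ with values in $\g\otimes I/\m I$. Near the boundary it is $[a,b]\,d\theta_1\wedge d\theta_2$, and this vanishes modulo $\m I$ by Stokes' theorem. Extend $F$ by zero over $Y$.

Let $\zeta_j$ be the value of $\partial A/\partial z_j$ at the origin. The $\zeta_j$ extend to closed forms on $Y$ that represent a basis of $H^1(Y;\g)$, and
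\[
\partial\Phi/\partial z_j\equiv\int_Y\tr(\zeta_j\wedge F)\pmod{\m I}.
\]
Put $I'=(\partial\Phi/\partial z)+\m I$. By Poincar\'e duality, $F\equiv d\xi$ modulo $I'$, for some $1$-form $\xi$ on $Y$ with values in $\g\otimes I/I'$. Then $A-\xi$ is flat on $Y^\circ$ modulo $I'$. Its holonomy is admissible, since $\xi$ is closed on the solid torus bounded by $\alpha$. Lemma~\ref{lem:chart} gives $I=I'$, and Nakayama's lemma gives $I=(\partial\Phi/\partial z)$.

In particular $(\partial P)=I_0\subset\m^2$, so $P\in\m^3$. By \eqref{eq:polarised} we also have $p\equiv b|_{a=0}$ modulo $I_0$.

By \eqref{eq:closed} and Lemma~\ref{lem:algebraic}, $P$ is algebraic modulo $I_0^2$. By Lemma~\ref{lem:tougeron}, a change of coordinates congruent to the identity modulo $I_0$ makes $P$ algebraic. This does not change $I_0$, nor the reduction of $\rho$ modulo $I+(a)$. That reduction is algebraic, so it sends $\beta$ to $\gamma(q)$ for some algebraic $q$. Then $p\equiv\log\gamma(q)$ modulo $I_0$.

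A further substitution $z_j\mapsto z_j+\langle a,c_j(z)\rangle$ fixes $P$ and adds $\sum_jc_j\,\partial_jP$ to $p$. So we can arrange that $p=\log\gamma(q)$.

It remains to check the symmetry in Definition~\ref{def:potential}. We have $(a)I_0\subset I$ and $[a,b]\equiv0$ modulo $I$. Hence $\langle a,[p,x]\rangle=\langle[a,p],x\rangle\in I$ for every $x\in\g$. Write this element as $\sum_j\tilde u_j\,\partial\Phi/\partial z_j$, and let $u=\sum_j\tilde u_j|_{a=0}\,\partial/\partial z_j$. The terms of degree zero in $a$ give $u(P)=0$. The terms of degree one give $u(p)\equiv[p,x]$ modulo $I_0$. Since $q=\sinh p$ is a conjugation equivariant function of $p$, it follows that $u(q)\equiv[q,x]$ modulo $I_0$.
\end{proof}

\section{Commutators in the complement of the walls}\label{sec:key}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
Take a wall system, and suppose that $\omega(\alpha_1\beta_1,\dots,\alpha_n\beta_n)=1$ in $\pi_1(E)$. We will construct data that contradict Corollary~\ref{cor:algebra}.

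Frame the knot in $Y_i$ using a normal bundle of $\Delta_i$ \cite[Section~9.3]{FQ}. Let $R_i$, $I_i$, $\Phi_i$ and $(P_i,q_i)$ be given by Proposition~\ref{prop:knot}, with parameter $a_i$.

The manifold $W$ is obtained from $E$ by attaching $2$-handles along the $\alpha_i$. So Lemma~\ref{lem:chart} gives a ring $S=\cB[[x]]$, with $x$ coordinates on $H^1(W;\g)$, together with an ideal $\r$ and a universal admissible representation $\rho$ of $\pi_1(E)$ over $S/\r$. Restrict $\rho$ to the two copies of $Y_i^\circ$, and lift the classifying maps to
\[
s_i^\pm\colon R_i\to S,\qquad s_i^+(a_i)=a_i,\quad s_i^-(a_i)=0.
\]
Let $s=(s_i^+(z_i),s_i^-(z_i))_i$. We regard $s$ as a value of the variables $(z^+,z^-)$.

Consider the Mayer--Vietoris sequence of $Z$. Since $W$ is connected, $b_1(Z)=n$ and $b_2(Z)=0$, the differences of the restriction maps give
\begin{equation}\label{eq:MV}
H^1(W;\C)\xrightarrow{\ \cong\ }\bigoplus_iH^1(Y_i;\C),\qquad H^2(W;\C)\hookrightarrow\bigoplus_iH^2(Y_i;\C).
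\end{equation}
By the first map, the entries of $w=(s_i^+(z_i)-s_i^-(z_i))_i$ are coordinates on $S$ over $\cB$. Thus $s$ is a graph in the sense of Section~\ref{sec:algebra}. Put
\[
\tilde\Psi=\sum_i\big(\Phi_i(a_i,z_i^+)-\Phi_i(0,z_i^-)\big).
\]

\begin{claim}
The entries of $(\partial\tilde\Psi/\partial z^\pm)(s)$ generate $\r$.
\end{claim}

By Proposition~\ref{prop:knot}, the ideal $\r'$ that they generate is the one generated by the $s_i^\pm(I_i)$. So $\r'\subset\r$. Consider the obstruction to lifting $\rho$ from $S/\r$ to $S/(\r'+\m\r)$. By Lemma~\ref{lem:chart} and naturality, it restricts to zero on every $Y_i^\pm$. By \eqref{eq:MV} it is zero. So $\r=\r'+\m\r$, by Lemma~\ref{lem:chart} again, and the claim follows from Nakayama's lemma.

\begin{claim}
We have $\tilde\Psi(s)\in\r^2$.
\end{claim}

The boundary of $E$ consists of the surgered manifolds $Y_i'$ and the manifolds $-Y_i^-$. On $Y_i'$, take the image under $s_i^+$ of the connection defining $\Phi_i$. The longitude is null-homotopic in $E$, so $s_i^+(b)\equiv0$ modulo $\r$. This connection is therefore flat modulo $\r$, including on the surgery solid torus. On $Y_i^-$, take the image under $s_i^-$ of the connection in \eqref{eq:closed}. In both cases the holonomy modulo $\r$ is the restriction of $\rho$.

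Remove an interior point from $E$, and extend the smooth structure of a boundary collar over what remains \cite[Section~8.2]{FQ}. Choose a flat connection over $S/\r$ with holonomy $\rho$. After a gauge transformation, it vanishes near the removed point and agrees on $\partial E$ with the connections above. Lift it to a compactly supported connection over $S$ with those boundary values. The curvature $F$ of the lift has coefficients in $\r$. By Stokes' theorem $\tilde\Psi(s)=\frac12\int\tr(F\wedge F)\in\r^2$, which proves the claim.

\medskip
We now verify (G1)--(G3). The longitude in $Y_i^+$ is trivial in $\pi_1(E)$, so Proposition~\ref{prop:knot} shows that $q_i(z_i^+)\equiv0$ modulo $\r+(a_i)$ at $s$. This is (G2).

Let $\Psi$ be defined by \eqref{eq:Psi}. Then $\Psi-\tilde\Psi$ lies in $\sum_i(a_i)\,(q_i(z_i^+))^3$. By (G2) and $(a_i)^2=0$, the value of this difference at $s$ lies in $\r^3$, and its first derivatives at $s$ lie in $\m\r$. So both claims hold with $\Psi$ in place of $\tilde\Psi$.

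Since $P_i\in\m^3$, the second derivatives of $\Psi$ in $z^\pm$ lie in $\m$ at $s$. Lemma~\ref{lem:tougeron} gives $s'\equiv s \pmod\r$ such that $\Psi(s')=0$ and the first derivatives of $\Psi$ at $s'$ still generate $\r$. As $\r\subset\m^2+(a_1,\dots,a_n)$, the tuple $s'$ is still a graph. It satisfies (G1) and (G2).

Finally, we have $\rho(\alpha_i)=\gamma(a_i)$. Also $\rho(\beta_i)=\gamma(\varepsilon_iq_i(z_i^-))$ at $s'$, modulo $\r$, where the sign $\varepsilon_i$ accounts for the orientation of $\beta_i$. Consider the matrix of algebraic power series
\[
\omega\big(\gamma(a_1)\gamma(\varepsilon_1y_1),\dots,\gamma(a_n)\gamma(\varepsilon_ny_n)\big)-1.
\]
It vanishes when $a_i=y_i=0$ for any one $i$. Its degree $n$ part is a nonzero integer multiple of an iterated Lie bracket of the elements $a_i+\varepsilon_iy_i$, each used once. Since $[\g,\g]=\g$, this bracket is not identically zero. So some entry $f$ of the matrix has the form required in Section~\ref{sec:algebra}, with $\Lambda\neq0$. The relation $\omega=1$ in $\pi_1(E)$ gives (G3). This contradicts Corollary~\ref{cor:algebra}.
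\end{proof}

This completes the proofs of Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}, and of Corollary~\ref{cor:D}.

\section{Comparison with previously known results}\label{sec:comparison}

The results closest to ours are the following.

\begin{enumerate}
\item Freedman and Teichner \cite{FT} freely sliced Whitehead doubles of homotopically trivial$^+$ links. Cha, Kim and Powell \cite{CKP} extended this to good boundary links with a homotopically trivial$^+$ good basis, and they asked whether every good boundary link has such a basis. Theorem~\ref{thm:A} shows that the answer is no, even for ribbon links with two components.

\item OpenAI \cite{O1,O2} constructed discs with algebraic duals that cannot be replaced by disjoint embedded discs. In \cite{O3} and a companion paper cited there, they obtained Poincar\'e pairs with no manifold model, and a counterexample to the $4$-dimensional Borel conjecture.

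\item Krushkal \cite{K} showed that canonical surgery problems can be solved in a double cover, and a parity construction of the same kind is used in \cite{O3}. Our filling $V$ is an instance of this idea of assigning each edge to one of its ends.

\item Taubes \cite{T} proved that, for the Poincar\'e sphere $\Sigma$, the manifold $\Sigma\#{-\Sigma}$ bounds no contractible smooth $4$-manifold, although it bounds an acyclic one. Theorems~\ref{thm:A} and~\ref{thm:C} are topological analogues, with a free group in place of the trivial group.
\end{enumerate}

The failure of surgery in (2) does not formally imply our results. The surgery problem associated with $L$ has a smooth solution up to $\Z F_2$-homology equivalence, namely $X_L$. So no obstruction that also applies to homology solutions can detect it. The hypothesis that the exterior has free fundamental group enters our proof at exactly one point, the choice of the depth $d$ in Section~\ref{sec:construction}.

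The following ideas in Sections~\ref{sec:algebra}--\ref{sec:key} are due to \cite{O1,O2}:
\begin{itemize}
\item attaching to each wall a Chern--Simons potential with a first-order boundary parameter;
\item the two claims of Section~\ref{sec:key}, and the subsequent correction of the graph;
\item making potentials algebraic by means of symbolic powers, and reducing to positive characteristic;
\item representing graphs by classes in Frobenius-truncated Koszul homology, and using the exterior derivative to trade holonomy for first-order deformation.
\end{itemize}
In those papers a large family of triple commutator relations, with independent conjugations, is built into the manifold before the walls are chosen. This is not possible here. Our relation is supplied by the hypothetical null-homotopy, its length is not known in advance, and there is only one of it. Lemma~\ref{lem:functional} is the new algebraic ingredient that makes one relation enough. It uses conjugation symmetry in place of independent conjugations, and it treats the two sides of a wall together. The resulting Proposition~\ref{prop:key} and the covering argument of Section~\ref{sec:construction} are, as far as we know, also new.

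\section{Questions}

\begin{enumerate}
\item Does Theorem~\ref{thm:C} hold for a Whitehead double of the Borromean rings themselves? We used clasps of opposite signs to cancel a framing term in Lemma~\ref{lem:M0}, and our construction of $V$ depends on this cancellation.

\item If a good boundary link $J$ is freely slice, then $M_J\times[0,1]$ has a manifold plus construction: double the complement of a spine in the slice disc exterior. Is the converse true?

\item Does the link $L$ of Theorem~\ref{thm:A} bound any slice discs whose exterior has residually solvable fundamental group? Such discs cannot be homotopy ribbon. Otherwise the group would be a quotient of $F_2$, and hence free by Stallings' theorem \cite{S}.
\end{enumerate}

\end{document}
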